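\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Laplace Spectrum Rigidity of Spheres of Revolution\\ Far from the Round One}
\author{Claude}
\date{Autonomous unpublished manuscript}

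\begin{document}
\maketitle

\begin{abstract}
We study the metrics on the two-sphere that have the same Laplace spectrum as a mirror symmetric sphere of revolution, without assuming that they have a circle of isometries. For almost every spheroid, with no restriction on the eccentricity, we prove that a $C^0$-close isospectral metric is isometric to the spheroid as soon as it has a $\Z_2\times\Z_2$-symmetry, or a single rotational symmetry of high order. With no symmetry assumption, we show that the spheroid is locally determined by its spectrum and finitely many further numbers. The same holds for all mirror symmetric spheres of revolution with one equator that satisfy a twist condition and two Diophantine conditions. An appendix contains a completeness theorem for squares of eigenfunctions.
\end{abstract}

\section{Introduction}

A basic question in spectral geometry is which closed surfaces can be recognized from the eigenvalues of their Laplacian. The round two-sphere can, because the heat invariants detect constant curvature. The next candidates are the spheres of revolution, and first of all the spheroids. Br\"uning and Heintze \cite{BH} proved that two isospectral mirror symmetric spheres of revolution are isometric, and Zelditch \cite{Z98} proved the same for analytic spheres of revolution of simple type. In both theorems \emph{both} metrics are assumed to be $S^1$-invariant. Zelditch asked in \cite{Z98} whether the assumption on the second metric can be removed.

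The lengths of the closed geodesics do not suffice for this. Abbondandolo and Mazzucchelli \cite{AM} showed that, among spheres of revolution with one equator, the marked length spectrum determines the geodesic flow but leaves an infinite-dimensional freedom for the metric. First order perturbation theory does not suffice either. On a mirror symmetric sphere of revolution, the simple and double eigenvalues are stationary under every conformal variation that is odd with respect to the mirror.

In this paper, we combine the closed geodesics with the heat invariants and with the multiplicities of the eigenvalues. We obtain local rigidity theorems in which the second metric has no continuous symmetry and the first one need not be close to round.

All metrics are smooth, and \emph{isospectral} means having the same Laplace eigenvalues with the same multiplicities. We consider metrics of revolution on $S^2\subset\R^3$,
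\[
g_0=\dd\sigma^2+r(\sigma)^2\dd\theta^2,\qquad \sigma\in[0,m],\quad \theta\in\R/2\pi\Z,
\]
that are invariant under the \emph{mirror} $(x,y,z)\mapsto(x,y,-z)$, so that $r(m-\sigma)=r(\sigma)$. We denote by $\mathcal G_s$ the set of those for which $m/2$ is the only critical point of $r$, with $r''(m/2)<0$ and, as a normalization, $r(m/2)=1$.

A geodesic with Clairaut constant $c\in(0,1)$ oscillates about the equator. Let $\Theta(c)$ be the increment of $\theta$ during one full oscillation. The function $\Theta$ extends smoothly to $[0,1]$. We call $g_0\in\mathcal G_s$ \emph{Diophantine} if there are $\gamma,A>0$ such that:
\begin{enumerate}[(D1)]\itemsep=0pt
\item $\Theta'$ has no zero in $[0,1]$;
\item $|q\,\Theta(1)/2\pi-p|\geq\gamma q^{-A}$ for all integers $p$ and $q\geq1$;
\item if two closed geodesics, possibly iterated, have length at most $T$ and are not related by a rotation and a change of parametrization, then their lengths differ by at least $\gamma T^{-A}$.
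\end{enumerate}
Condition (D1) is the twist condition, and (D3) is a quantitative form of the simplicity of the length spectrum assumed in \cite{Z98}. Our first result is the following.

\begin{maintheorem}\label{thmA}
Let $g_0\in\mathcal G_s$ be Diophantine. There exist a $C^0$-neighborhood $\mathcal U$ of $g_0$ and an integer $N$ with the following property. A metric $g\in\mathcal U$ that is isospectral to $g_0$ is isometric to $g_0$, provided that one of these conditions holds:
\begin{enumerate}[$(i)$]\itemsep=0pt
\item $g$ is invariant under the mirror and under the half-turn $(x,y,z)\mapsto(-x,-y,z)$;
\item $g$ is invariant under one rotation about the $z$-axis of finite order at least $N$.
\end{enumerate}
\end{maintheorem}

The proof rests on a result that requires no symmetry of $g$. By uniformization, every metric on $S^2$ is isometric to one of the form $e^{2f}g_0$. If the metric is isospectral and $C^0$-close to $g_0$, then $f$ can be chosen small (Lemma \ref{l:uniformization}).

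\begin{maintheorem}\label{thmB}
Let $g_0\in\mathcal G_s$ be Diophantine. There exist $\delta>0$, constants $C_k$, and a finite sum $E$ of eigenspaces of $g_0$, with $L^2$-orthogonal projector $\Pi_E$, such that
\[
\|f\|_{C^k}\leq C_k\|\Pi_Ef\|_{L^2}\qquad\forall k\geq0
\]
whenever $e^{2f}g_0$ is isospectral to $g_0$ and $\|f\|_{C^0}\leq\delta$. In particular, $f=0$ if $\Pi_Ef=0$.
\end{maintheorem}

Thus, among all nearby metrics, $g_0$ is determined by its spectrum and finitely many Fourier coefficients of the conformal factor. The hypothesis of these theorems can be checked for the spheroids
\[
\Sigma_b:=\{x^2+y^2+z^2/b^2=1\},\qquad b>0.
\]

\begin{maincorollary}\label{corC}
The conclusions of Theorems \ref{thmA} and \ref{thmB} hold for $\Sigma_b$ for every $b\in(0,+\infty)$ outside a set of Hausdorff dimension zero.
\end{maincorollary}

These results do not answer Zelditch's question in full. They are local, and we are not able to remove the finite symmetry from Theorem \ref{thmA}. Remark \ref{r:missing} describes what is missing.

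Let us compare them with earlier work. The closest analogue of Theorem \ref{thmA}\,(i) concerns plane domains. Hezari and Zelditch \cite{HZ12} proved that every ellipse is infinitesimally spectrally rigid among smooth $\Z_2\times\Z_2$-symmetric domains, and pointed out that this leaves room for deformations that are flat or non-differentiable in the parameter. Theorem \ref{thmA} excludes these for spheres of revolution, as well as isospectral sequences converging to $g_0$. For ellipses of small eccentricity, global uniqueness was proved in \cite{HZ22}. On the sphere, an argument of Forni, Siburg and Zelditch, sketched in \cite[Section 8.2]{Z04}, derives a weak form of integrability for isospectral metrics with simple length spectrum. Isospectral invariants attached to invariant tori were studied by Popov and Topalov \cite{PT}. On the two-torus, Henheik, Kaloshin, Li and Vig \cite{HKLV} proved that generic Liouville metrics are rigid under conformal isospectral deformations that are linear in the parameter.

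\medskip
\noindent\textbf{Proof ideas and organization of the paper.}
The $j$-th heat invariant of $e^{2f}g_0$ differs from that of $g_0$ by a linear term $\int W_jf$, plus a term that controls $\|f\|^2_{H^j}$. The difficulty is that the linear term is a priori much larger than the second one. We show that isospectrality forces it to be quadratically small, in a norm that does not depend on $j$.

In Section \ref{s:torus}, we recall the torus action that commutes with the geodesic flow of $g_0$. In Section \ref{s:tori}, we deduce from the wave trace that an isospectral perturbation cannot break a torus of closed geodesics. This idea comes from \cite{HZ22}, and the resulting bound is of the type used in \cite{ADK}. The bound deteriorates with the period. We remove this loss in Section \ref{s:quadratic} by one averaging step, based on the estimates of Section \ref{s:cohomological}.

Theorem \ref{thmB} is proved in Section \ref{s:B}. It allows us to extract a non-zero limit direction from any isospectral sequence converging to $g_0$. In Section \ref{s:A}, we prove Theorem \ref{thmA} by ruling out such a direction. For this we use a version of Borg's theorem \cite{Bo}, proved in Appendix \ref{s:borg}, and the determinant of the Laplacian along the deformations described in \cite{AM}. Corollary \ref{corC} is proved in Section \ref{s:spheroids}.

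\section{The torus action}\label{s:torus}

Until the end of Section \ref{s:A}, we fix a Diophantine metric $g_0\in\mathcal G_s$. Constants denoted by $C$ depend only on $g_0$ and on the displayed indices.

Let $h=|\xi|_{g_0}$ and $M=\{h=1\}\subset T^*S^2$. We identify functions on $M$ with functions on $T^*S^2\setminus0$ that are homogeneous of degree one, and we write $\|\cdot\|_s$ for the $C^s$-norm on $M$. The Hamiltonian flow $\Phi_H^t$ of such a function $H$ commutes with dilations, so it induces a flow on $M$. The Poisson bracket $\{H,G\}$ is the derivative of $G$ along $\Phi_H^t$. We denote by $\iota$ the involution $\xi\mapsto-\xi$.

Let $p_1=\xi(\partial_\theta)$. Its restriction $c\colon M\to[-1,1]$ is Clairaut's integral. The circles $\Gamma^\pm=\{c=\pm1\}$ are the two lifts of the equator, and we set $\Gamma=\Gamma^+\cup\Gamma^-$. For $c\in(0,1)$, let $\tau(c)$ be the length of one full oscillation, and put
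\[
I(c):=c+\frac{\tau(c)-c\,\Theta(c)}{2\pi}.
\]
We use the following classical facts, see \cite[Section 6]{CdV80}, \cite[Section 1]{Z98} and \cite[Section 4]{AM}. The function $I$ extends to a smooth even function on $[-1,1]$, and
\[
I'=1-\Theta/2\pi,\qquad I-cI'=\tau/2\pi>0\qquad\text{on }[0,1].
\]
The functions $p_1$ and $p_2:=h\,I(p_1/h)$ generate an action of $\T^2=(\R/2\pi\Z)^2$, which is free on $M\setminus\Gamma$. On the cone over $M\setminus\Gamma$ we get action-angle coordinates $(\vartheta,p)$, in which the Liouville form is $p\cdot\dd\vartheta$. Here $\vartheta=0$ on the covectors that are based at a fixed point of the equator and point north. In these coordinates,
\begin{equation}\label{e:flow}
\Phi_h^t(\vartheta,p)=(\vartheta+t\omega(c),p),\qquad \omega(c):=\frac{(-I'(c),1)}{I(c)-cI'(c)}.
\end{equation}

The circles $\Gamma^\pm$ are non-degenerate critical manifolds of $c$. Near $\Gamma^\pm$ there are therefore coordinates in $S^1\times\C$ in which $1-|c|$ is the squared modulus of the second coordinate and $\T^2$ acts by rotations of the two factors. The circle generated by $p_2\mp p_1$ fixes $\Gamma^\pm$ and acts freely nearby, so it rotates $\C$ with weight $\pm1$. We fix a Riemannian metric on $M$ that is invariant under $\T^2$ and $\iota$ and is a flat product in these coordinates.

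By (D1), $I''$ has no zero. Set
\[
\VV:=\bigl\{v\in\Z^2\mid v_2\geq1,\ |v_1|<v_2|I'(1)|\bigr\}.
\]
For $v\in\VV$, define $c_v$ by $I'(c_v)=-v_1/v_2$, and let $T_v:=\{c=c_v\}$. The orbits on $T_v$ close up in the homology class $v$ at the time
\[
\ell(v)=2\pi v_2/\omega_2(c_v)=2\pi\bigl(v_1c_v+v_2I(c_v)\bigr),
\]
which is comparable to $|v|$. These orbits and the iterates of the equator are all the closed geodesics. The involution $\iota$ maps $T_v$ to $T_{\bar v}$, where $\bar v=(-v_1,v_2)$.

\section{Persistence of the periodic tori}\label{s:tori}

We call a function $F$ on $M$ \emph{admissible} if $h+F=|\xi|_g\circ\chi$, where $\chi$ is a homogeneous symplectomorphism of $T^*S^2\setminus0$ commuting with $\iota$, and the metric $g$ either is isospectral to $g_0$ or has the same set of lengths of closed geodesics as $g_0$. The aim of this section is the following estimate.

\begin{Proposition}\label{p:tori}
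There is $B>0$ such that, for every admissible $F$, every $v\in\VV$ and every $z\in T_v$,
\[
\Bigl|\int_0^{\ell(v)}F(\Phi_h^t(z))\,\dd t\Bigr|\leq C|v|^B\|F\|_3^2 .
\]
\end{Proposition}

Fix $v$, and set $\ell=\ell(v)$, $H=h+F$ and $\varepsilon=\|F\|_3$. Let $\delta=\delta_0|v|^{-A-2}$. By (D2) and (D3), we can choose a small constant $\delta_0$ such that:
\begin{itemize}\itemsep=0pt
\item the only closed geodesics of $g_0$ with length within $2\delta$ of $\ell$ are those of the classes $v$ and $\bar v$;
\item the interval $[c_v-2\delta,c_v+2\delta]$ lies in $(-1,1)$, and does not contain $0$ unless $v=\bar v$.
\end{itemize}
We put $J:=(\ell-\delta,\ell+\delta)$ and $U:=\{|c-c_v|<\delta\}\subset M$.

We write $O_*(X)$ for a quantity bounded by $C|v|^CX$. We may assume that $\varepsilon\leq\varepsilon_0|v|^{-B_0}$, with $\varepsilon_0$ as small and $B_0$ as large as we wish, because otherwise the estimate is trivial for $B\geq B_0+1$. Each of the quantities $O_*(\sqrt\varepsilon)$ below is then much smaller than $\delta$.

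By \eqref{e:flow}, the derivatives of $\Phi_h^t$ on $M$ grow polynomially in $t$. The isotopy $\Phi_h^{-t}\circ\Phi_H^t$ is generated by $F\circ\Phi_h^t$. Hence
\begin{equation}\label{e:close}
\Phi_h^{-t}\circ\Phi_H^t=\mathrm{id}+O_*(\varepsilon)\quad\text{in }C^1(M),\qquad |t|\leq\ell+1.
\end{equation}

\begin{Lemma}\label{l:location}
Every closed orbit of $H$ with period in $J$ lies in the set where $\bigl||c|-|c_v|\bigr|<\delta/4$.
\end{Lemma}

\begin{proof}
Let $\Phi_H^t(z)=z$ with $t\in J$. By \eqref{e:close}, $\dist(\Phi_h^{-t}(z),z)=O_*(\varepsilon)$. Suppose that $\dist(z,\Gamma)\leq\sqrt\varepsilon$. Then $\Phi_h^{-t}$ moves a point of $\Gamma$ by $O_*(\sqrt\varepsilon)$. So $\dist(t,2\pi\Z)=O_*(\sqrt\varepsilon)$, which contradicts the choice of $\delta$.

Thus $\dist(z,\Gamma)>\sqrt\varepsilon$, and the orbit map $\T^2\to M$ through $z$ contracts distances at most by a factor comparable to $\sqrt\varepsilon$. Therefore
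\[
t\,\omega(c(z))=2\pi w+O_*(\sqrt\varepsilon)
\]
for some $w\in\Z^2$ with $1\leq w_2\leq C|v|$. In particular $w_1/w_2=-I'(c(z))+O_*(\sqrt\varepsilon)$, and (D2) shows that $w\in\VV$. By (D1), $c(z)=c_w+O_*(\sqrt\varepsilon)$, and then $t=\ell(w)+O_*(\sqrt\varepsilon)$. The choice of $\delta$ gives $w\in\{v,\bar v\}$.
\end{proof}

Next we describe the closed orbits in $U$. Near $U$, the action-angle coordinates and their inverse have derivatives $O_*(1)$, so \eqref{e:close} holds in these coordinates too. Consequently, for $0\leq t\leq\ell+1$ and $p$ in the cone over $U$, the Hamilton--Jacobi equation
\[
\partial_tS+H(\vartheta,\partial_\vartheta S)=0,\qquad S(0,\vartheta,p)=\vartheta\cdot p,
\]
has a solution that is homogeneous in $p$ and satisfies $\Phi_H^t(\partial_pS,p)=(\vartheta,\partial_\vartheta S)$. It has the form $S=\vartheta\cdot p-th(p)+S_1$, where $S_1$ is periodic in $\vartheta$ and is $O_*(\varepsilon)$ in $C^2$ on $\{h=1\}$. On $\{h=1\}$, the equation gives
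\begin{equation}\label{e:transport}
\partial_tS_1+\omega\cdot\partial_\vartheta S_1=-F+O_*(\varepsilon^2).
\end{equation}

Write $p=s\,(c,I(c))$ with $s>0$, and define $\psi$ by
\[
S-\vartheta\cdot p+2\pi v\cdot p=s\,\psi(t,\vartheta,c),\qquad\text{so that}\qquad \psi=2\pi\bigl(v_1c+v_2I(c)\bigr)-t+S_1.
\]
The critical points of $s\psi$ with respect to $(\vartheta,s,c)$ are the points of the closed orbits of $H$ with period $t$ and class $v$. Since $|v|\delta$ is small, no other class occurs in $U$ for $t\in J$.

The equation $\psi=0$ has a unique solution $t=\mathcal T(\vartheta,c)$, which is $O_*(\varepsilon)$-close in $C^2$ to $2\pi(v_1c+v_2I(c))$. The latter function has a non-degenerate critical point at $c_v$. Hence $\mathcal T(\vartheta,\cdot)$ has a unique critical point $c(\vartheta)=c_v+O_*(\varepsilon)$, and it is non-degenerate. Set
\[
L\colon\T^2\to J,\qquad L(\vartheta):=\mathcal T(\vartheta,c(\vartheta)).
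\]
The critical points of $L$ are the projections to $\T^2$ of the points of the above closed orbits, and its critical values are their periods. By \eqref{e:transport},
\begin{equation}\label{e:L}
L(\vartheta)=\ell-\int_0^\ell F(\vartheta-t\omega(c_v),c_v)\,\dd t+O_*(\varepsilon^2).
\end{equation}
So Proposition \ref{p:tori} follows from the next lemma.

\begin{Lemma}\label{l:constant}
The function $L$ is identically equal to $\ell$.
\end{Lemma}

\begin{proof}
The maximum and the minimum of $L$ are lengths of closed geodesics of $g$ lying in $J$. If $g$ and $g_0$ have the same lengths, we are done.

Assume that $g$ is isospectral to $g_0$ and that $t_1:=\max L\neq\ell$. The case of the minimum is identical. Choose $\varrho\geq0$ in $C_c^\infty(J\setminus\{\ell\})$ with $\varrho(t_1)=1$. The singular support of the wave trace in $(0,+\infty)$ consists of lengths of closed geodesics \cite{DG}. Applying this to $g_0$, we get
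\begin{equation}\label{e:smooth}
Z(\nu):=\int\varrho(t)e^{i\nu t}\tr e^{-it\sqrt{\Delta_g}}\,\dd t=O(\nu^{-\infty})\qquad\text{as }\nu\to+\infty.
\end{equation}
We now compute $Z(\nu)$ from the flow of $g$. In this computation $g$, $\chi$ and $v$ are fixed, and no uniformity is needed.

Let $P$ be a pseudodifferential operator of order zero with non-negative principal symbol. We take it microlocally equal to the identity on $\chi(\{|c-c_v|<\delta/4\})$ and to zero outside $\chi(\{|c-c_v|<\delta/2\})$. Its transpose $P^{T}$ has the same properties with respect to $\bar v$, because $\chi$ commutes with $\iota$. The kernel of $e^{-it\sqrt{\Delta_g}}$ is symmetric, so $P$ and $P^T$ give the same trace against it. By Lemma \ref{l:location} and propagation of singularities, the rest of phase space contributes a function that is smooth on $J$. Hence, up to a factor $1$ or $2$ and an error $O(\nu^{-\infty})$, we may insert $P$ in the trace in \eqref{e:smooth}.

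We use the following standard form of Egorov's theorem, see \cite{CdV77} and \cite[Section 2]{HS}. The restriction of $\chi$ to the cone over $U$, seen as a subset of $T^*\T^2$, is quantized by a microlocally unitary Fourier integral operator, acting on sections of a flat Hermitian line bundle over $\T^2$, that preserves principal and subprincipal symbols. It conjugates $\sqrt{\Delta_g}$ to an operator with principal symbol $H$ and vanishing subprincipal symbol.

The sections $e^{i\vartheta\cdot p}$, with $p$ in a translate of $\Z^2$, form an orthogonal basis. The conjugate of $e^{-it\sqrt{\Delta_g}}P$ maps $e^{i\vartheta\cdot p}$ to $e^{iS}a$, modulo rapidly decreasing terms. Here $a(t,\vartheta,p)$ is a classical symbol of order zero, whose leading term is $|\det\partial_\vartheta\partial_pS|^{1/2}$ times the principal symbol of $P$ at the initial point. We sum the diagonal matrix elements by Poisson's formula. Only the term indexed by $v$ has stationary points with $t\in J$. So, up to a non-zero constant factor and an error $O(\nu^{-\infty})$, $Z(\nu)$ equals
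\[
\nu^2\int e^{i\nu(t+s\psi(t,\vartheta,c))}\varrho(t)\,a\bigl(t,\vartheta,\nu s(c,I(c))\bigr)\,s\,(I-cI')\,\dd t\,\dd s\,\dd c\,\dd\vartheta .
\]
For each $\vartheta$, the phase has exactly one critical point in $(t,s,c)$, and there $t=L(\vartheta)$ and $c=c(\vartheta)$. It is non-degenerate because $\partial_t\psi\neq0$ and $\partial_c^2\mathcal T\neq0$, so its signature does not depend on $\vartheta$. Stationary phase yields
\[
Z(\nu)=\mathrm{const}\cdot\nu^{1/2}\Bigl(\int_{\T^2}e^{i\nu L}\varrho(L)\,a_0\,\dd\vartheta+O(\nu^{-1})\Bigr),
\]
with a non-zero constant and a smooth positive function $a_0$.

Let $\mu$ be the push-forward by $L$ of the positive measure $\varrho(L)a_0\,\dd\vartheta$. By \eqref{e:smooth}, its Fourier transform is $O(|\nu|^{-1})$. Hence $\mu$ has a density in $L^2(\R)$, and the Cauchy--Schwarz inequality gives
\[
\mu([t_1-\eta,t_1])=o(\sqrt\eta)\qquad\text{as }\eta\downarrow0 .
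\]
On the other hand, $L$ attains its maximum along the projection of a closed orbit, which is an immersed curve. So $L\geq t_1-\eta$ on a strip of width comparable to $\sqrt\eta$ around this curve, and $\mu([t_1-\eta,t_1])$ is at least a positive constant times $\sqrt\eta$. This is a contradiction.
\end{proof}

\section{The cohomological equation}\label{s:cohomological}

We decompose smooth functions on $M$ as $F=\sum_{k\in\Z^2}F_k$, where $F_k$ has weight $k$ for the $\T^2$-action. Thus $F_0$ is the average of $F$. Let $D:=\{h,\cdot\}$. Then
\[
(Dw)_k=i\,d_kw_k,\qquad d_k:=k\cdot\omega(c).
\]
With $B$ as in Proposition \ref{p:tori}, define
\[
[F]:=\sup_{v\in\VV}\ \sup_{z\in T_v}\ |v|^{-B}\Bigl|\int_0^{\ell(v)}F(\Phi_h^t(z))\,\dd t\Bigr| .
\]

\begin{Proposition}\label{p:division}
There are real linear operators $\WW$ and $\RR$ on $C^\infty(M)$ such that
\[
F=D\WW F+\RR F,\qquad \RR D=0,\qquad(\RR F)_0=F_0,
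\]
and such that $\WW F$ is odd under $\iota$ when $F$ is even. For all integers $s\geq0$ and all $N\geq1$,
\begin{gather}
\|\WW F\|_s+\|\RR F\|_s\leq C_s\|F\|_{s+5},\label{e:tame}\\
\|\RR F\|_0\leq C_s\bigl(N^{2B+2}[F]+N^{-s}\|F\|_{s+3}\bigr).\label{e:R}
\end{gather}
\end{Proposition}

\begin{proof}
The function $\varpi:=(1-c^2)^{1/2}$ is comparable to the distance from $\Gamma$. As $c$ runs through $[-1,1]$, the direction of $\omega(c)$ turns with non-zero speed through an angle less than $\pi$. Together with (D2), this shows that for $k\neq0$ there are two cases:
\begin{equation}\label{e:lower}
\begin{aligned}
&d_k\text{ has a single zero }c_k\in(-1,1),\ \text{ and }\ |d_k|\geq C^{-1}|k|\,|c-c_k|;\\
&d_k\text{ has no zero},\ \text{ and }\ |d_k|\geq C^{-1}|k|\,\varpi^2 .
\end{aligned}
\end{equation}
In the second case, set $R_k:=0$. In the first case, let $\pi_k$ be the projection onto $\{c=c_k\}$ along the gradient lines of $c$, and set
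\[
R_k:=\zeta\Bigl(\frac{c-c_k}{1-c_k^2}\Bigr)\,F_k\circ\pi_k .
\]
Here $\zeta$ is a fixed even smooth function with support in $[-\frac18,\frac18]$ and $0\leq\zeta\leq\zeta(0)=1$. In both cases $w_k:=(F_k-R_k)/(id_k)$ is smooth. We claim that
\begin{equation}\label{e:mode}
\|w_k\|_s+\|R_k\|_s\leq C_s\|F_k\|_{s+2},
\end{equation}
uniformly in $k$.

We estimate the derivatives of order $s$ at a point $z\notin\Gamma$. By symmetry we may assume $c(z)\geq0$. Let $\rho=\varpi(z)$, and let $\Omega$ be the component of $\{\rho/2\leq\varpi\leq2\rho\}$ containing $z$. Rescale lengths on $\Omega$ by $\rho^{-1}$. In the rescaled metric, the functions $c/\rho^2$ and $d_k/(|k|\rho^2)$ have uniformly bounded derivatives of every positive order, and the gradient of $c/\rho^2$ is bounded away from zero. If $z$ is in the support of $R_k$, then the torus $\{c=c_k\}$ lies in $\Omega$, and $\pi_k$ and the cutoff have uniformly bounded derivatives too. Division by a function with a uniformly simple zero costs one derivative. Hence \eqref{e:lower} gives
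\[
\rho^s\bigl(|\nabla^sw_k(z)|+|\nabla^sR_k(z)|\bigr)\leq C_s\,\rho^{-2}\max_{j\leq s+1}\sup_\Omega\rho^j|\nabla^jF_k| .
\]
This is the required bound if $c(z)\leq1/2$.

The function $F_k$ has weight $\pm(k_2-k_1)$ for the rotation about $\Gamma^+$, so it vanishes on $\Gamma^+$ to order $|k_2-k_1|$. If $|k_2-k_1|\geq s+2$, Taylor's formula bounds the right-hand side by $C_s\rho^s\|F_k\|_{s+2}$, as required.

It remains to consider $c(z)>1/2$ and $|k_2-k_1|\leq s+1$. On $[0,1]$ we have $k_2-k_1I'=(k_2-k_1)+k_1\Theta/2\pi$ and $\Theta>0$. Except for finitely many such $k$, it follows that $|d_k|\geq C^{-1}|k|$ on $\{c\geq0\}$. Then $R_k=0$ near $z$, and the bound is clear. Each of the finitely many remaining $k$ satisfies \eqref{e:mode} with its own constant, because $d_k\neq0$ on $\Gamma$. This proves the claim.

Define $\WW F:=\sum_{k\neq0}w_k$ and $\RR F:=F_0+\sum_{k\neq0}R_k$. Since $\|F_k\|_{s+2}\leq C_s|k|^{-3}\|F\|_{s+5}$, we obtain \eqref{e:tame}. The three identities hold by construction, and $\RR$ commutes with $\iota$ and with complex conjugation. The operator $D$ is real, anticommutes with $\iota$, and is injective on functions with zero $\T^2$-average. So $\WW$ is real and anticommutes with $\iota$.

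We finally prove \eqref{e:R}. If $d_k$ has a zero, then $\{c=c_k\}=T_v$ with $v=\pm(-k_2,k_1)$. The restriction of $F_k$ to $T_v$ is a Fourier component of the mean of $F$ along the closed orbits. Thus $\|R_k\|_0\leq C|k|^B[F]$. We use this bound for $|k|\leq N$, and the bound $\|R_k\|_0\leq C_s|k|^{-s-3}\|F\|_{s+3}$ for $|k|>N$.

Similarly, $|F_0|\leq C|v|^B[F]$ on $T_v$. Restrict $F_0$ to the half-circle of unit covectors $\{\vartheta=0\}$, parametrized by $\beta=\arccos c\in[0,\pi]$. The values of $\beta$ that correspond to tori with $|v|\leq CN^2$ are $1/N$-dense. Near any point, we interpolate $F_0$ by a polynomial at $s$ of these values, with mutual distances between $1/N$ and $C_s/N$. This gives $\|F_0\|_0\leq C_s(N^{2B}[F]+N^{-s}\|F\|_s)$ for large $N$. For bounded $N$, and for $s=0$, this bound is trivial.
\end{proof}

\section{A quadratic estimate}\label{s:quadratic}

We now remove the factor $|v|^B$ from Proposition \ref{p:tori}, at the level of torus averages. The quadratic map
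\[
\mathfrak q(F):=-\tfrac12\{\WW F,F+\RR F\}_0
\]
is continuous from $C^{11}$ to $C^0$, by \eqref{e:tame}.

\begin{Proposition}\label{p:quadratic}
Every admissible $F$ in a suitable $C^\infty$-neighborhood of zero satisfies
\[
\|F_0-\mathfrak q(F)\|_0\leq C\|F\|_{11}^3 .
\]
\end{Proposition}

\begin{proof}
Let $a=2B+2$, and fix an integer $s\geq\max\{6a,21\}$. Let $G\neq0$ be admissible with $\|G\|_{s+3}\leq1$. By interpolation $\|G\|_3\leq C\|G\|_0^{7/8}$, so $[G]\leq C\|G\|_0^{7/4}$ by Proposition \ref{p:tori}. Choosing $N=\|G\|_0^{-1/(4a)}$ in \eqref{e:R}, we find
\begin{equation}\label{e:superlinear}
\|\RR G\|_0\leq C\|G\|_0^{3/2}.
\end{equation}

An admissible $F$ is even under $\iota$. So $w:=\WW F$ is odd, and its flow commutes with $\iota$. Therefore
\[
G:=(h+F)\circ\Phi_w^1-h
\]
is admissible, and it satisfies \eqref{e:superlinear} when $F$ is $C^\infty$-small. Since $\{w,h\}=\RR F-F$, Taylor's formula gives
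\[
G=\RR F+Q,\qquad Q:=\int_0^1\{w,tF+(1-t)\RR F\}\circ\Phi_w^t\,\dd t .
\]
Put $\varepsilon=\|F\|_{11}$. By \eqref{e:tame},
\[
\|Q\|_5\leq C\varepsilon^2,\qquad\|Q_0+\mathfrak q(F)\|_0\leq C\varepsilon^3 .
\]
From $\RR D=0$ we get $\RR^2=\RR$, and so $\RR G=\RR F+\RR Q$. By \eqref{e:tame} and \eqref{e:superlinear}, the small number $y=\|\RR F\|_0$ satisfies
\[
y\leq C\varepsilon^2+C(y+\varepsilon^2)^{3/2}.
\]
Hence $y\leq C\varepsilon^2$ and $\|G\|_0\leq C\varepsilon^2$. A second application of \eqref{e:superlinear} gives $\|\RR G\|_0\leq C\varepsilon^3$. The average of $\RR G$ is $G_0=F_0+Q_0$, and the claim follows.
\end{proof}

We shall use this estimate in the following form, where $\dd A$ is the area form of $g_0$.

\begin{Lemma}\label{l:multiplier}
Let $W\in C^\infty(S^2)$ be invariant under the rotations and the mirror. There is a quadratic form $\mathcal B_W$ on $C^\infty(S^2)$, continuous for the $C^{11}$-norm, such that
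\[
\int_{S^2}Wf\,\dd A=\mathcal B_W(f)+O\bigl(\|f\|_{C^{11}}^3\bigr)
\]
for all $C^\infty$-small $f$ such that $e^{2f}g_0$ is isospectral to $g_0$ or has the same lengths of closed geodesics.
\end{Lemma}

\begin{proof}
Since $r''(m/2)\neq0$, $W$ is a smooth function of $r^2\in[0,1]$. Write it as $W(r)$, and set
\[
\kappa(c):=\frac{\dd}{\dd c}\Bigl(c\int_0^{\pi/2}W(c\sin\phi)\sin\phi\,\dd\phi\Bigr).
\]
Then $W(r)=\frac1{2\pi}\int_0^{2\pi}\kappa(r\cos\beta)\,\dd\beta$. This is Abel's inversion formula, and can be checked on the monomials $r^{2n}$. Thus $W$ is the average of $\kappa\circ c$ over the fibers of $M\to S^2$. The Liouville measure $\mathrm{vol}$ of $M$ is $\T^2$-invariant. Hence, regarding $f$ as a function on $M$,
\[
\int_{S^2}Wf\,\dd A=\frac1{2\pi}\int_M\kappa(c)f\,\dd\mathrm{vol}=\frac1{2\pi}\int_M\kappa(c)f_0\,\dd\mathrm{vol}.
\]
The function $F=e^{-f}-1$ on $M$ is admissible. Proposition \ref{p:quadratic} gives $f_0=\frac12(f^2)_0-\mathfrak q(f)+O(\|f\|_{C^{11}}^3)$.
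\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{s:B}

We identify $S^2$ conformally with the Riemann sphere by means of $e^{x+i\theta}$, where $x=\int_{m/2}^\sigma\dd\sigma/r$. Let $\mathcal S$ be the set of all $f\in C^\infty(S^2)$ such that $e^{2f}g_0$ is isospectral to $g_0$. By a theorem of Osgood, Phillips and Sarnak \cite{OPS2}, every sequence of isospectral metrics on a closed surface has a subsequence that converges in $C^\infty$ after pull-back by diffeomorphisms.

\begin{Lemma}\label{l:uniformization}
\begin{enumerate}[$(i)$]\itemsep=0pt
\item For every $\delta>0$, the set $\mathcal S_\delta:=\{f\in\mathcal S\mid\|f\|_{C^0}\leq\delta\}$ is compact in $C^\infty$.
\item Let $g_i$ be isospectral to $g_0$ and converge to $g_0$ in $C^0$. Then $g_i$ is isometric to $e^{2f_i}g_0$, with $f_i\to0$ in $C^\infty$. If $g_i$ is invariant under the mirror, or under a rotation of finite order about the $z$-axis, then so is $f_i$.
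\end{enumerate}
\end{Lemma}

\begin{proof}
Let $(f_i)$ be a sequence in $\mathcal S$. Uniformization depends continuously on the metric in the $C^\infty$-topology. So, along a subsequence, $e^{2f_i}g_0=\alpha_i^*(e^{2\tilde f_i}g_0)$ with $\alpha_i$ conformal and $(\tilde f_i)$ convergent in $C^\infty$. If $(\alpha_i)$ is unbounded in the conformal group, a subsequence of the measures $e^{2f_i}\dd A$ converges weakly to a point mass. Otherwise $(f_i)$ has a subsequence that converges in $C^\infty$. This proves (i).

For (ii), let $\varphi_i$ be the orientation-preserving conformal map from $(S^2,g_i)$ to the Riemann sphere that fixes $0$, $1$ and $\infty$, and define $f_i$ by $g_i=\varphi_i^*(e^{2f_i}g_0)$. The Beltrami coefficients tend to zero uniformly, so $\varphi_i\to\mathrm{id}$ uniformly \cite{AB}. Hence $e^{2f_i}\dd A\to\dd A$ weakly. By the first paragraph, $(f_i)$ is relatively compact in $C^\infty$, and zero is its only limit point.

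If $g_i$ is invariant under a rotation of finite order, the conjugate of this rotation by $\varphi_i$ is a M\"obius map of the same order fixing $0$ and $\infty$. It therefore generates the same group of rotations. If $g_i$ is invariant under the mirror, the conjugate is an anticonformal involution that exchanges $0$ and $\infty$ and fixes $1$. It is therefore the mirror.
\end{proof}

The heat trace has an expansion $\tr e^{-t\Delta_g}\sim\sum_{j\geq0}a_j(g)t^{j-1}$. For $j\geq3$,
\[
a_j(g)=\int_{S^2}\bigl(\gamma_j|\nabla^{j-2}K_g|^2+P_j\bigr)\dd A_g ,
\]
where $K_g$ is the curvature, $\gamma_j\neq0$, and $P_j$ is a universal polynomial in the covariant derivatives of $K_g$ of order at most $j-3$, see \cite{BGO,OPS2}.

Fix $j\geq15$ and take $g=e^{2f}g_0$. The integrand is a smooth function of the $j$-jet of $f$, which we expand at $f=0$. After integration by parts, the linear term is $\int W_jf\,\dd A$, where $W_j$ is smooth and invariant under the isometries of $g_0$. Since $K_g=e^{-2f}(K_{g_0}+\Delta_{g_0}f)$, the quadratic term is $\gamma_j|\nabla^{j-2}\Delta_{g_0}f|^2$ plus products in which at most one factor has order $j$. Therefore
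\begin{align*}
a_j(g)-a_j(g_0)={}&\int W_jf\,\dd A+\gamma_j\|\nabla^{j-2}\Delta_{g_0}f\|_{L^2}^2\\
&+O\bigl(\|f\|_{H^j}\|f\|_{H^{j-1}}+\|f\|_{C^j}\|f\|_{H^j}^2\bigr).
\end{align*}

Let $f\in\mathcal S$ be $C^\infty$-small. The left-hand side vanishes. By Lemma \ref{l:multiplier} and the embedding $H^{14}\subset C^{11}$, the linear term is $O(\|f\|_{H^{j-1}}^2)$. Ellipticity of $\Delta_{g_0}$ now gives $\|f\|_{H^j}\leq C_j\|f\|_{H^{j-1}}$. By interpolation, there is a neighborhood $\mathcal N_j$ of zero in $\mathcal S$ on which
\begin{equation}\label{e:reverse}
\|f\|_{H^j}\leq C_j\|f\|_{L^2}.
\end{equation}
The set $\mathcal S_1\setminus\mathcal N_j$ is relatively compact and stays away from zero. So \eqref{e:reverse} holds on all of $\mathcal S_1$, with a larger constant.

Choose a finite sum $E$ of eigenspaces such that $\|f-\Pi_Ef\|_{L^2}\leq(2C_{15})^{-1}\|f\|_{H^{15}}$ for all $f$. Then $\|f\|_{L^2}\leq2\|\Pi_Ef\|_{L^2}$ on $\mathcal S_1$. Together with \eqref{e:reverse}, this proves Theorem \ref{thmB}. The argument works for any $\delta$, with $E$ and $C_k$ depending on it.

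\section{Proof of Theorem \ref{thmA}}\label{s:A}

Let $(f_i)$ be a sequence in $\mathcal S\setminus\{0\}$ converging to zero. By Theorem \ref{thmB}, a subsequence of $f_i/\|f_i\|_{L^2}$ converges in $C^\infty$ to a function $u\neq0$. We call $u$ a \emph{limit direction} of the sequence. Let $K$ be the curvature of $g_0$, and set
\[
\mathcal J(f):=\int_{S^2}\bigl(|\nabla f|^2+2Kf\bigr)\dd A,\qquad \mathcal Q(f):=\int_{S^2}|\nabla f|^2\dd A+2\mathcal B_K(f).
\]
For the functions $f$ to which Lemma \ref{l:multiplier} applies, we have
\begin{equation}\label{e:JQ}
\mathcal J(f)=\mathcal Q(f)+O\bigl(\|f\|_{C^{11}}^3\bigr).
\end{equation}

\begin{Lemma}\label{l:limit}
A limit direction $u$ satisfies $\Pi u\Pi=0$ for every eigenprojector $\Pi$ of $\Delta_{g_0}$, and $\mathcal Q(u)=0$.
\end{Lemma}

\begin{proof}
The area is a spectral invariant, so $\int u\,\dd A=0$. This settles the eigenvalue zero. Let $\Pi$ belong to an eigenvalue $\lambda>0$. The eigenvalues of $e^{-2f_i}\Delta_{g_0}$ near $\lambda$ are $\lambda(1-2\mu)+O(\|f_i\|_{C^2}^2)$, where $\mu$ runs through the eigenvalues of $\Pi f_i\Pi$ on the range of $\Pi$. They all equal $\lambda$, and $\Pi f_i\Pi$ is self-adjoint. So $\Pi f_i\Pi=O(\|f_i\|_{L^2}^2)$, and $\Pi u\Pi=0$.

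Polyakov's formula \cite{OPS1} states that
\[
\log\det\Delta_{e^{2f}g_0}-\log\det\Delta_{g_0}=-\mathcal J(f)/12\pi
\]
when the two metrics have the same area. Hence $\mathcal J(f_i)=0$, and \eqref{e:JQ} gives $\mathcal Q(u)=0$.
\end{proof}

\begin{Lemma}\label{l:even}
Let $u$ be continuous and invariant under the mirror and the half-turn. If $\Pi u\Pi=0$ for every eigenprojector $\Pi$, then $u=0$.
\end{Lemma}

\begin{proof}
The Fourier series of $u$ in $\theta$ has the form $\sum_nu_{2n}(\sigma)e^{2in\theta}$, with $u_{2n}(m-\sigma)=u_{2n}(\sigma)$. If $y(\sigma)e^{in\theta}$ is an eigenfunction with $y$ real, then $y(\sigma)e^{-in\theta}$ is one with the same eigenvalue. The matrix element of $u$ between them is $2\pi\int u_{2n}y^2r\,\dd\sigma$, so this integral vanishes. By Proposition \ref{p:borg}, $u_{2n}=0$.
\end{proof}

\begin{Lemma}\label{l:odd}
Let $u\in C^\infty(S^2)$ be invariant under the rotations and odd under the mirror. Then $\mathcal Q(u)\geq0$, with equality only if $u$ is a multiple of $r'$.
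\end{Lemma}

\begin{proof}
The function $u/r'$ is smooth on $S^2$ and even under the mirror. So $\psi:=-r\,(u/r')'$ is smooth, odd under the mirror, and zero at the poles. For small $t$, consider the metric
\[
g_t:=(1+t\psi)^2\dd\sigma^2+r^2\dd\theta^2 .
\]
Since $\psi$ is odd, the meridian arcs $\{r\geq\rho\}$ have the same length for $g_t$ and for $g_0$. By \cite[Theorem B]{AM}, the two metrics have the same lengths of closed geodesics.

A conformal coordinate for $g_t$ is $x-tu/r'$. Using it, we see that $g_t$ is isometric to $e^{2f_t}g_0$, with $f_t=tu+O(t^2)$ in $C^\infty$. By \eqref{e:JQ},
\begin{equation}\label{e:Jt}
\mathcal J(f_t)=t^2\mathcal Q(u)+O(t^3).
\end{equation}

We now compute the left-hand side. Write $g_0=e^{2\phi_0(x)}(\dd x^2+\dd\theta^2)$, so that $Ke^{2\phi_0}=-\phi_0''$ and $\phi_0'\to\mp1$ as $x\to\pm\infty$. Let $f$ be invariant under the rotations, and set $\phi=\phi_0+f$. Then
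\[
\frac{\mathcal J(f)}{2\pi}=\lim_{\eta\to-\infty}\Bigl(\int_{\{\phi>\eta\}}(\phi'^2+1)\,\dd x-\int_{\{\phi_0>\eta\}}(\phi_0'^2+1)\,\dd x\Bigr).
\]
Indeed, integration by parts on $\{\phi_0>\eta\}$ produces the boundary term $-2f(+\infty)-2f(-\infty)$, and the change of the domain of integration produces its opposite.

For $f=f_t$, we have $e^\phi=r$ and $\dd x=(1+t\psi)\dd\sigma/r$ in the first integral. Hence
\[
\frac{\mathcal J(f_t)}{2\pi}=\int_0^m\Bigl(\frac{r'^2}{1+t\psi}-r'^2+t\psi\Bigr)\frac{\dd\sigma}{r}=t^2\int_0^m\frac{r'^2\psi^2}{r}\,\dd\sigma+O(t^3),
\]
where the linear term vanishes because $\psi$ is odd. Comparing with \eqref{e:Jt}, we get $\mathcal Q(u)=2\pi\int r'^2\psi^2r^{-1}\dd\sigma$. This vanishes only if $u/r'$ is constant.
\end{proof}

We can now prove Theorem \ref{thmA}. Suppose that statement (i) fails for every neighborhood of $g_0$. By Lemma \ref{l:uniformization}, there is a sequence $f_i\to0$ in $\mathcal S\setminus\{0\}$ that is invariant under the mirror and the half-turn. A limit direction has the same symmetries, so it vanishes by Lemmas \ref{l:limit} and \ref{l:even}. This is a contradiction.

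Suppose that statement (ii) fails for every neighborhood and every $N$. Then there is a sequence $f_i\to0$ in $\mathcal S$ such that $e^{2f_i}g_0$ is not isometric to $g_0$, and $f_i$ is invariant under a rotation of order $N_i\to\infty$. The translations in $x$ are conformal and commute with the rotations. To first order, they change the conformal factor of $g_0$ by a multiple of $r'$. By the implicit function theorem, we can pull back by small translations so that $\int f_ir'\,\dd A=0$.

A limit direction $u$ is then invariant under all rotations and orthogonal to $r'$. The mirror commutes with the eigenprojectors, so the even part of $u$ satisfies the hypothesis of Lemma \ref{l:even} and vanishes. Thus $u$ is odd. By Lemmas \ref{l:limit} and \ref{l:odd}, it is a multiple of $r'$. Hence $u=0$, and this contradiction concludes the proof.

\begin{Remark}\label{r:missing}
The same argument would remove all symmetry assumptions from Theorem \ref{thmA}, if one knew that the only functions satisfying the conclusion of Lemma \ref{l:limit} are the divergences of conformal vector fields. We do not know whether this holds for spheroids of large eccentricity.
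\end{Remark}

\section{Diophantine spheroids}\label{s:spheroids}

In this section we prove Corollary \ref{corC}, by showing that $\Sigma_b$ is Diophantine for all $b$ outside a set of Hausdorff dimension zero. We assume $b\neq1$.

Parametrize $\Sigma_b$ by $(\cos\alpha\cos\theta,\cos\alpha\sin\theta,b\sin\alpha)$. The metric is
\[
w^2\dd\alpha^2+\cos^2\!\alpha\,\dd\theta^2,\qquad w^2=1+(b^2-1)\cos^2\alpha .
\]
Along a geodesic with Clairaut constant $c\in(0,1)$, set $y=1-c^2$ and define $\phi$ by $\sin\alpha=\sqrt y\,\sin\phi$. Clairaut's relation gives $\dd s=w\,\dd\phi$ and $\dd\theta=cw\cos^{-2}\!\alpha\,\dd\phi$, where $\cos^2\alpha=\cos^2\phi+c^2\sin^2\phi$. All the integrals below are over $\phi\in[0,2\pi]$.

Since $\int c\cos^{-2}\!\alpha\,\dd\phi=2\pi$, we have
\[
\Theta(c)=2\pi+(b^2-1)\int\frac{c\,\dd\phi}{1+w}.
\]
The $c$-derivative of the integrand is positive, because $w-c\,\partial_cw=(1+(b^2-1)\cos^2\phi)/w>0$. This proves (D1). Moreover $\Theta(1)=2\pi b$. So (D2) holds unless $b$ is rational or a Liouville number, and these numbers form a set of Hausdorff dimension zero.

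For (D3), restrict $b$ to a compact interval that does not contain $1$. Constants may depend on this interval. A vector $v$ belongs to $\VV$ when $|v_1|/v_2<|b-1|$, that is, for $b$ in a subinterval. There $\ell(v)$ is a smooth function of $b$. The first variation of length gives $b\,\partial_b\ell(v)=\int(\dd z/\dd s)^2\dd s$ along the closed geodesic. Hence
\[
b\,\partial_b\log\ell(v)=\mu(b,y_v),\qquad y_v:=1-c_v^2,\qquad \mu(b,y):=y\,\frac{\int\Lambda^{-1}\cos^2\phi\,\dd\phi}{\int\Lambda\,\dd\phi},
\]
where $\Lambda=w/b=(1-k\sin^2\phi)^{1/2}$ and $k=(1-b^{-2})y<1$. The same formula holds for the iterates of the equator, with $y=0$.

Put $X=\int\Lambda^{-1}\dd\phi$ and $Y=\int\Lambda^{-1}\sin^2\phi\,\dd\phi$. Then $\mu=y(X-Y)/(X-kY)$. Legendre's formulas for the complete elliptic integrals read $\partial_k(k(X-Y))=X/2$ and $\partial_k(X-kY)=-Y/2$. They give
\[
\partial_y\mu=\frac{X^2-kY^2}{2(X-kY)^2}>0,
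\]
because $0<Y<X$ and $k<1$.

Consider two families of closed geodesics of length at most $T$, not related by a reversal. There are $O(T^4)$ such pairs. If they are different iterates of the same family, their lengths differ by a definite amount. Otherwise there are two cases.
\begin{itemize}
\item The families have classes $v$ and $v'$ with $|v_1|/v_2\neq|v_1'|/v_2'$. These fractions differ by at least $C^{-1}T^{-2}$. Hence so do $|c_v|$ and $|c_{v'}|$, and $|y_v-y_{v'}|\geq C^{-1}T^{-4}$.
\item One family has class $v$ and the other is an iterate of the equator. Then $y_v\geq C^{-1}\bigl(|b-1|-|v_1|/v_2\bigr)$.
\end{itemize}
In both cases, the ratio of the two lengths is strictly monotone on the interval of those $b$ for which both families exist. Moreover, the values of $b$ for which the lengths differ by less than $\eta\leq1$ lie in an interval of length at most $CT^4\sqrt\eta$.

In particular, only countably many $b$ give an exact coincidence of lengths. For $A>8$, let $\mathcal E_A$ be the set of those $b$ for which some pair has difference less than $T^{-A}$, for infinitely many integers $T$. For each $T$ we have $O(T^4)$ intervals of length $O(T^{4-A/2})$. So $\mathcal E_A$ has Hausdorff dimension at most $5/(A/2-4)$. If $b$ gives no exact coincidence and $b\notin\mathcal E_A$, then (D3) holds with this $A$ and some $\gamma>0$. Since $\bigcap_A\mathcal E_A$ has dimension zero, Corollary \ref{corC} follows.

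\appendix

\section{Completeness of the squares of eigenfunctions}\label{s:borg}

The following is a linearized form of Borg's uniqueness theorem for symmetric potentials \cite{Bo}. The endpoints are singular in our situation, so we include a proof. Here $g_0$ is any mirror symmetric metric of revolution on $S^2$, with any number of equators. In particular, Lemma \ref{l:even} holds for all such metrics.

\begin{Proposition}\label{p:borg}
Let $n\geq0$ be an integer, and let $u\colon[0,m]\to\C$ be continuous with $u(m-\sigma)=u(\sigma)$. Suppose that $\int_0^mu\,y^2r\,\dd\sigma=0$ whenever $y(\sigma)e^{in\theta}$ is an eigenfunction of $\Delta_{g_0}$. Then $u=0$.
\end{Proposition}

\begin{proof}
Let $y(\sigma,\lambda)$ be the solution of
\[
-(ry')'+n^2y/r=\lambda ry,\qquad y\sim\sigma^n\quad\text{as }\sigma\downarrow0 .
\]
It is entire in $\lambda$. Set $\alpha(\lambda)=y(m/2,\lambda)$ and $\beta(\lambda)=(ry')(m/2,\lambda)$. Integration by parts gives
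\begin{equation}\label{e:lagrange}
\operatorname{Im}\lambda\int_0^{m/2}|y|^2r\,\dd\sigma=\operatorname{Im}(\alpha\bar\beta).
\end{equation}
So the zeros of $\alpha\beta$ are real. Letting $\operatorname{Im}\lambda\to0$, we see that $\alpha'\beta-\alpha\beta'>0$ on the real axis, and hence they are simple. At such a zero, $y$ is even or odd about $m/2$ and gives an eigenfunction. Therefore the entire function
\[
\Psi(\lambda):=\int_0^{m/2}u\,y^2r\,\dd\sigma
\]
vanishes at all the zeros of $\alpha\beta$, and $\Xi:=\Psi/(\alpha\beta)$ is entire.

By \eqref{e:lagrange}, $|\Xi(\lambda)|\leq\|u\|_{C^0}/|\operatorname{Im}\lambda|$. On the circle $|\lambda|=R$ we have $|\lambda^2-R^2|=2R|\operatorname{Im}\lambda|$. The maximum principle then gives $|(\lambda^2-R^2)\Xi(\lambda)|\leq2R\|u\|_{C^0}$ for $|\lambda|\leq R$. Letting $R\to\infty$, we conclude that $\Psi=0$.

Suppose that $u\neq0$. Let $\sigma_1$ be the largest point of the support of $u|_{[0,m/2]}$. Pick $\sigma_0\in(0,\sigma_1)$, and use the variable $x=\sigma-\sigma_0\in[0,d]$, where $d=\sigma_1-\sigma_0$. Take $\lambda=-\nu^2$ with $\nu\to+\infty$. Then $y$ is positive and increasing. Let $Y$ be the multiple of $\sqrt r\,y$ that equals $1$ at $x=0$. It is uniformly bounded for $\sigma\leq\sigma_0$, it satisfies $Y'(0)\geq-C$, and on $[0,d]$ it solves
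\[
Y''=(\nu^2+q)Y,\qquad q:=(\sqrt r)''/\sqrt r .
\]
Let $e$ and $s$ be the solutions of this equation with $e(0)=1$, $e(d)=0$ and $s(0)=0$, $s'(0)=1$. For large $\nu$ we have $0\leq e\leq1$, $e'(0)\leq-\nu/2$ and $0\leq s\leq C\exp(\nu d)$. So $Y=e+a(\nu)s$ with $a(\nu)\geq1$. The identity $\int uY^2\dd\sigma=0$ therefore implies
\[
\int_0^du\,s^2\,\dd x=O(\exp(\nu d)).
\]

The transformation operator \cite[Chapter 1]{Ma} gives
\[
\nu s(x)=\sinh\nu x+\int_0^xG(x,t)\sinh\nu t\,\dd t,
\]
with a continuous kernel $G$ that does not depend on $\nu$. Squaring, we obtain
\[
2\nu^2s(x)^2=\cosh2\nu x-1+\int_0^xV(x,t)\cosh2\nu t\,\dd t,
\]
with a bounded kernel $V$. The function $\tilde u(t):=u(t)+\int_t^dV(x,t)u(x)\,\dd x$ thus satisfies
\[
\int_0^d\tilde u(t)\exp(2\nu t)\,\dd t=O\bigl(\nu^2\exp(\nu d)\bigr).
\]
The growth rate of a Laplace transform along the positive real axis determines the right endpoint of the support. Hence $\tilde u=0$ almost everywhere on $[d/2,d]$. This is a homogeneous Volterra equation for $u$, so $u=0$ on $[d/2,d]$. This contradicts the choice of $\sigma_1$.
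\end{proof}

\end{document}
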